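\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Delaunay's theorem for Serrin-type overdetermined problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the planar domains contained in a strip that carry a positive solution of a Serrin-type overdetermined problem, for a class of equations which includes the Helmholtz, Allen--Cahn and constant mean curvature equations. No periodicity or symmetry is assumed. Besides a disk and a straight strip, there is exactly one family of such domains. Its members are periodic and are parametrized by their neck size. This was known only for the torsion equation, through integrable systems. We also construct, in every dimension, periodic domains of all neck sizes between the cylinder and a chain of tangent balls. The classification rests on a tangency principle, which follows from two maximum principles and the Jordan curve theorem.
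\end{abstract}

\maketitle

\section{Introduction and Main results}

This paper is concerned with the shape of a domain that carries a solution of an overdetermined elliptic problem, in a situation where symmetry alone does not determine that shape.

\subsection{From Serrin's theorem to Delaunay's surfaces}
Let $\Omega\subset\R^N$, $N\ge2$, be a domain and let $c>0$. Consider the problem
\begin{align}
-\dv\Big(g(|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big)=f(u),\quad u>0,&\qquad\text{in }\Omega,\label{eq}\\
u=0,\quad |\nabla u|=c,&\qquad\text{on }\partial\Omega.\label{bc}
\end{align}
Serrin \cite{Se} proved that a smooth bounded domain with a solution is a ball. Cao, Wei and Zhan \cite{CWZ} obtained the same conclusion for degenerate operators and arbitrary bounded domains, and they also treated ring-shaped domains. These results are the counterparts of Alexandrov's theorem on closed surfaces of constant mean curvature.

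For noncompact surfaces, the basic classification theorem is due to Korevaar, Kusner and Solomon \cite{KKS}. A properly embedded surface of constant mean curvature which lies in a solid cylinder is rotationally symmetric. It therefore belongs to Delaunay's family of periodic surfaces, which joins the cylinder to a chain of tangent spheres. The first half of this statement has an analogue for overdetermined problems, found by Ros and Sicbaldi \cite{RS}. The second half is much harder to transfer. A rotational surface solves an ordinary differential equation, whereas a rotational solution of \eqref{eq}--\eqref{bc} still solves a free boundary problem in two variables. Two questions thus arise:
\begin{itemize}
\item[(Q1)] Is there a complete Delaunay family of solutions of \eqref{eq}--\eqref{bc}?
\item[(Q2)] Does it contain every unbounded solution domain that lies in a cylinder?
\end{itemize}

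\subsection{Main results}
We answer (Q1) in every dimension and (Q2) in the plane, under the following assumptions.
\begin{itemize}
\item[$(\mathcal A)$] We have $g(s)=s\,\theta(s^2)$, the functions $\theta$ and $f$ are real analytic in a neighborhood of $[0,\infty)$, and $g'>0$ on $[0,\infty)$.
\item[$(\mathcal B)$] One of the following holds:
\begin{itemize}
\item[$(\mathcal B_1)$] $g(s)=s$, and $f(t)/t$ is nonincreasing on $(0,\infty)$;
\item[$(\mathcal B_2)$] $f$ is nonincreasing on $[0,\infty)$.
\end{itemize}
\end{itemize}
The data $f,g,c$ are fixed throughout. We put $n=N-1$ and write $X=(x,y)\in\R\times\R^n$ and $r=|y|$.

\begin{definition}
A \emph{solution} is a pair $(\Omega,u)$ satisfying \eqref{eq}--\eqref{bc}, where $\Omega$ is a connected open set with $C^2$ boundary, $u$ is $C^2$ up to the boundary, and $\nabla u$ is bounded. It is a \emph{tube} if $\Omega$ is unbounded and $|y|$ is bounded on $\Omega$. A tube in $\R^2$ is called a \emph{band}. A tube is \emph{unduloidal} if, after a translation,
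\[
\Omega=\{|y|<\varphi(x)\},\qquad u=u(x,r),
\]
where $\varphi>0$ and $u$ are even and $2L$-periodic in $x$, and $\varphi'<0$ on $(0,L)$. We call $\min\varphi$ the \emph{neck radius} and $\max\varphi$ the \emph{bulge radius}.
\end{definition}

No bound on the curvature of $\partial\Omega$ is imposed. If $g(s)=s$ and $f$ grows at most linearly, the bound on $\nabla u$ is automatic; see Lemma \ref{grad}.

We begin with the rigidity theorem.

\begin{theorem}\label{th1}
Let $N=2$ and assume $(\mathcal A)$ and $(\mathcal B)$. Then every band is either a straight strip or unduloidal. Two bands with the same neck radius coincide up to a translation.
\end{theorem}

For existence we need the two extremes of the expected family to be present.
\begin{itemize}
\item[$(\mathcal C)$] There is a solution in a ball of radius $R$, and a solution in a cylinder $\{|y|<\rho\}$.
\end{itemize}
The radii $R$ and $\rho$ are unique by Lemma \ref{comp}.

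\begin{theorem}\label{th2}
Let $N\ge2$ and assume $(\mathcal A)$, $(\mathcal B)$ and $(\mathcal C)$. For every $b\in(0,\rho)$ there is an unduloidal tube $\Omega_b$ with neck radius $b$, profile $\varphi_b$ and half-period $L_b$, such that:
\begin{itemize}
\item[(i)] as $b\to\rho$, the profiles $\varphi_b$ converge smoothly to the constant $\rho$;
\item[(ii)] as $b\to0$, we have $L_b\to R$ and $\varphi_b(x)\to\sqrt{R^2-x^2}$ uniformly on $[-R,R]$. That is, $\Omega_b$ converges to a chain of tangent balls.
\end{itemize}
\end{theorem}

In the plane the two theorems give a complete classification.

\begin{theorem}\label{th3}
Let $N=2$ and assume $(\mathcal A)$, $(\mathcal B)$ and $(\mathcal C)$. Up to rigid motions, the solution domains contained in a strip are exactly the disk of radius $R$, the strip $\{|y|<\rho\}$, and the bands $\Omega_b$ with $0<b<\rho$. The band $\Omega_b$ depends continuously on $b$, and its bulge radius is a decreasing bijection from $(0,\rho)$ onto $(\rho,R)$.
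\end{theorem}

\begin{example}\label{ex}
All three assumptions hold in the following cases.
\begin{itemize}
\item[(1)] The Helmholtz equation $\Delta u+\lambda u=0$, $\lambda>0$. Here $R$ and $\rho$ are the radii of the balls of $\R^N$ and $\R^{N-1}$ whose first Dirichlet eigenvalue is $\lambda$.
\item[(2)] The capillary problem $g(s)=s/\sqrt{1+s^2}$, $f\equiv1$. The graph of $u$ has constant mean curvature and meets a hyperplane at a constant acute angle. Here $R=Ng(c)$ and $\rho=(N-1)g(c)$.
\item[(3)] The Allen--Cahn equation $\Delta u+u-u^3=0$ with $0<c<1/\sqrt2$. Indeed, in any dimension, the boundary slope of the positive Dirichlet solution in a ball depends continuously on the radius, with limiting values $0$ and $1/\sqrt2$.
\item[(4)] The torsion equation $-\Delta u=1$, with $R=Nc$ and $\rho=(N-1)c$.
\end{itemize}
\end{example}

We now describe the earlier work. Nontrivial tubes close to a cylinder were discovered by Sicbaldi \cite{Si} for the Helmholtz equation, and Schlenk and Sicbaldi \cite{SS} showed that they form a smooth local branch. Local branches were then obtained by Fall, Minlend and Weth \cite{FMW} for the torsion equation, and by Ruiz, Sicbaldi and Wu \cite{RSW} for general nonlinearities. Del Pino, Pacard and Wei \cite{DPW} constructed tubes close to large dilations of Delaunay surfaces for equations of Allen--Cahn type. D\'avila, del Pino, Musso and Wheeler \cite{DDMW} found torsion bands close to a chain of disks. All these constructions are perturbative.

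Global results were obtained recently for the torsion equation in the plane. Cerezo, Fern\'andez and Mira \cite{CFM} answered (Q1) by an explicit construction with elliptic functions. Hauswirth and Mira \cite{HM} then answered (Q2), using the mKdV hierarchy and isospectral deformations. Thus Theorem \ref{th3} in case (4) is due to \cite{CFM,HM}, and we give a different proof of it. Hauswirth and Mira suggest that a global classification should also hold for the Helmholtz equation, and they note that their proof does not apply to it. Theorem \ref{th3} establishes this classification in the plane. To our knowledge, (Q2) had not been answered for any equation other than the planar torsion equation, and (Q1) was open for $N\ge3$ even for the torsion and Helmholtz equations.

\begin{remark}
In cases (1) and (4), a planar solution domain of finite topology with at most two ends lies in a strip \cite{RS}. Theorem \ref{th3} then classifies solutions by their topology alone. By lifting to the plane, it also lists all bounded solution domains, ring-shaped or not, in a flat cylinder $\mathbb S^1\times\R$.
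\end{remark}

We do not prove uniqueness for $N\ge3$; see Remark \ref{higher}. The degenerate operators allowed in \cite{CWZ} are not covered either.

\subsection{Idea of the proof}
The key fact is that two bands with the same axis coincide as soon as their boundaries are tangent at one point (Proposition \ref{tangent}). The profiles therefore behave like the solutions of an autonomous and reversible second order differential equation.

To prove this, we look at the difference of two solutions in two ways. By $(\mathcal B)$, each of its nodal domains must reach the free boundary. After a hodograph transformation, on the other hand, it satisfies a maximum principle up to the free boundary, so no nodal domain can be cut off from the axis. At a tangency point at least three nodal sectors meet. The middle one has to return to the free boundary, and in doing so it cuts off one of its neighbors.

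Comparison by translation is classical for free boundary flows \cite{Gi}. Planar nodal arguments are used for other uniqueness problems in \cite{FL,Mi}, and the reduction to a phase plane is reminiscent of \cite{FM}.

Theorem \ref{th2} follows from a degree argument. The a priori estimates come from the fact that $\varphi(x)^2+x^2$ is convex for every periodic tube (Lemma \ref{convex}).

\subsection{Organization of the paper}
Section \ref{s2} collects the comparison principle, the rotational symmetry of tubes and the linear theory. Theorem \ref{th1} is proved in Section \ref{s3}, and Theorems \ref{th2} and \ref{th3} in Section \ref{s4}.

\section{Comparison, symmetry and linearization}\label{s2}

From now on $(\mathcal A)$ and $(\mathcal B)$ are in force. The vector field $\Phi(p)=\theta(|p|^2)p$ is analytic and $D\Phi$ is symmetric and positive definite. Equation \eqref{eq} reads $\dv\Phi(\nabla u)+f(u)=0$. By the theorem of Kinderlehrer and Nirenberg \cite{KN}, for every solution $\partial\Omega$ is analytic and $u$ is analytic up to $\partial\Omega$. We extend $u$ by zero outside $\Omega$. Derivatives on $\partial\Omega$ are taken from inside, and $\nu$ is the outer unit normal.

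\subsection{The comparison principle}
In case $(\mathcal B_1)$ the next proof adapts the argument of Brezis and Oswald \cite{BO}.

\begin{lemma}\label{comp}
Let $(\Omega_1,u_1)$ and $(\Omega_2,u_2)$ be solutions on whose domains $|y|$ is bounded.
\begin{itemize}
\item[(i)] No connected component of $\{u_1>u_2\}$ is contained in $\Omega_2$.
\item[(ii)] If $\Omega_1\subset\Omega_2$ and $\partial\Omega_1\cap\partial\Omega_2\neq\emptyset$, then the two solutions coincide.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that a component $D$ lies in $\Omega_2$. It also lies in $\Omega_1$, and $u_1=u_2$ on $\partial D$. Both functions are bounded and Lipschitz. Let $\zeta=\zeta(x)$ be a compactly supported cutoff with $\zeta=1$ on $[-T,T]$ and $\int_D|\nabla\zeta|^2\le C/T$.

Under $(\mathcal B_2)$, test the difference of the equations with $\zeta^2(u_1-u_2)\mathbf 1_D$. Since the gradients are bounded, we get $\int_D\zeta^2|\nabla(u_1-u_2)|^2\le C/T$. Hence $u_1-u_2$ is a positive constant in $D$, which is impossible because it vanishes on $\partial D$.

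Under $(\mathcal B_1)$, put $U_i=u_i+\varepsilon$ and $W=U_1^2-U_2^2$. Test the equation for $u_i$ with $\zeta^2\mathbf 1_DW/U_i$ and subtract. This gives
\[
\int_D\zeta^2(U_1^2+U_2^2)\Big|\nabla\log\frac{U_1}{U_2}\Big|^2+2\int_D\zeta W\,\nabla\zeta\cdot\nabla\log\frac{U_1}{U_2}
=\int_D\zeta^2W\Big(\frac{f(u_1)}{U_1}-\frac{f(u_2)}{U_2}\Big).
\]
The modulus of the second term is at most half the first term plus $C/T$. Since $f(u_2)\ge-Cu_2$, the integrand on the right is bounded above uniformly in $\varepsilon$, and its limit as $\varepsilon\to0$ is nonpositive. We let $\varepsilon\to0$ using Fatou's lemma, and then let $T\to\infty$. It follows that $u_1=\tau u_2$ in $D$ for a constant $\tau>1$. Both functions then vanish on $\partial D$, so $D=\Omega_1=\Omega_2$. This contradicts $|\nabla u_1|=|\nabla u_2|=c$ on the boundary.

(ii) By (i), $u_2-u_1\ge0$. This function solves a linear elliptic equation in $\Omega_1$, and it vanishes together with its gradient at a common boundary point. By Hopf's lemma it vanishes in $\Omega_1$, and hence $\Omega_1=\Omega_2$.
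\end{proof}

In particular, $\Omega$ determines $u$. Thus a solution in a straight cylinder is a function of $r$ only. Moreover, there is at most one admissible radius for a cylinder, and at most one for a ball.

\begin{lemma}\label{grad}
Let $g(s)=s$, and let $u$ solve \eqref{eq}--\eqref{bc} classically, with no bound assumed on $\nabla u$. If $|f(u)|\le K(1+u)$ and $\operatorname{dist}(\cdot,\partial\Omega)\le K$ in $\Omega$, then $|\nabla u|\le C(N,K,c)$.
\end{lemma}

\begin{proof}
Fix $X\in\Omega$, let $d=\operatorname{dist}(X,\partial\Omega)$, and set $v(Z)=u(X+dZ)/d$ in $B_1$. Then $|\Delta v|\le K'(1+v)$ with $K'=K'(K)$. Let $m=\inf_{B_{1/2}}v$. Harnack's inequality for $1+v$ gives $v\le C(1+m)$ in $B_{1/2}$.

In $B_1\setminus\overline{B_{1/2}}$ let $(\Delta-K')v_1=0$ and $(\Delta-K')v_2=-K'$, where $v_1=1$ on $\partial B_{1/2}$ and all other boundary values are zero. The maximum principle gives $v\ge mv_1-v_2$. At a point of $\partial B_1$ which corresponds to a point of $\partial\Omega$, we obtain $c\ge m|\nabla v_1|-|\nabla v_2|$. Hence $m\le C$, and the interior gradient estimate bounds $\nabla v(0)=\nabla u(X)$.
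\end{proof}

\subsection{Rotational symmetry}
The following result is proved by the tilted plane argument of \cite{KKS}, which was adapted to semilinear overdetermined problems in \cite{RS}. We include the proof because we need the quasilinear case and strict monotonicity up to the boundary.

\begin{proposition}\label{sym}
After a translation in $y$, every tube has the form $\Omega=\{|y|<\varphi(x)\}$, $u=u(x,r)$, where $\varphi:\R\to(0,\infty)$ is analytic and $u_r<0$ for $0<r\le\varphi(x)$.
\end{proposition}

\begin{proof}
Let $H$ be an open half-space with inner unit normal $e$, and let $X'$ denote the reflection of $X$ in $\partial H$. For $P\in\overline\Omega\cap\overline H$, call the pair $(P,H)$ \emph{good} if either $P\in H$ and $u(P')>u(P)$, or $P\in\partial H$ and $\partial_eu(P)<0$. Otherwise call it \emph{bad}. Goodness is an open condition on such pairs, because $u|_\Omega$ has a local $C^1$ extension which is negative outside $\overline\Omega$. We use Serrin's touching principle \cite{Se}:
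\begin{itemize}
\item[(T)] If $(P,H)$ is bad and $u(X')\ge u(X)$ for all $X\in H$ near $P$, then $\Omega$ and $u$ are symmetric in $\partial H$.
\end{itemize}
Indeed, according to the position of $P$, the strong maximum principle, Hopf's lemma or Serrin's corner lemma gives $u(X')=u(X)$ in $\Omega\cap H$ near $P$. By analyticity this identity holds in a component of $\Omega\cap\Omega'$. Both sides vanish on the boundary of this component, which is therefore equal to $\Omega$ and to $\Omega'$.

Fix a unit vector $\omega\in\R^n$. Put $H_t=\{y\cdot\omega>t\}$ and $S=\overline\Omega\cap\{x=0\}$. Let $\alpha$ be the largest $t$ for which some pair $(P,H_t)$ with $P\in S$ is bad. This number exists if $S\ne\emptyset$; otherwise put $\alpha=-\infty$.

Fix $t_0>\alpha$ and let $H_t^\varepsilon=\{y\cdot\omega-\varepsilon x>t\}$. By compactness, if $\varepsilon>0$ is small, all pairs $(P,H_t^\varepsilon)$ with $P\in S$ and $t\ge t_0$ are good. The set of all $(P,t)$ with $t\ge t_0$ and $P\in\overline\Omega\cap\overline{H_t^\varepsilon}\cap\{x\ge0\}$ is compact. If it contains a bad pair, choose one with $t$ maximal. Then $P\in\{x>0\}$, and (T) shows that $\Omega$ is symmetric in $\partial H^\varepsilon_t$. Thus $\Omega$ lies in two nonparallel cylinders and is bounded, a contradiction. So all these pairs are good.

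We let $\varepsilon\to0$ and argue in the same way in $\{x\le0\}$. This gives $u(X')\ge u(X)$ in $H_t$ for all $t>\alpha$. The inequality fails for very negative $t$, so $S\neq\emptyset$ and $\alpha$ is finite. By (T), the solution is symmetric in $\partial H_\alpha$. It has no second symmetry hyperplane parallel to this one. Hence (T) also shows that $\partial_\omega u<0$ in $\overline\Omega\cap H_\alpha$.

As $\omega$ varies, all the symmetry hyperplanes pass through the barycenter of a fixed nonempty cross-section. This gives rotational symmetry and $u_r<0$ off the axis. The choice of the section $x=0$ was arbitrary, so the connected set $\Omega$ projects onto the whole axis. Its sections are balls, and $\varphi$ is analytic by the implicit function theorem.
\end{proof}

All tubes will be written in this form.

\subsection{Jacobi fields and bifurcation from the cylinder}
Given a solution, put $A=D\Phi(\nabla u)$ and $\beta=-u_{\nu\nu}/c$. Note that $A\nu=g'(c)\nu$ on $\partial\Omega$. A \emph{Jacobi field} is a function $v$ such that
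\[
\LL v:=\dv(A\nabla v)+f'(u)v=0\ \text{ in }\Omega,\qquad \partial_\nu v=\beta v\ \text{ on }\partial\Omega .
\]
The associated quadratic form is
\[
Q(v)=\int_\Omega\big(A\nabla v\cdot\nabla v-f'(u)v^2\big)-g'(c)\int_{\partial\Omega}\beta v^2 .
\]
By \eqref{bc}, $\nu$ is an eigenvector of $D^2u$ on $\partial\Omega$. Together with the invariance of \eqref{eq}, this shows that the derivative of $u$ along any Killing field of $\R^N$ is a Jacobi field. If $v$ and $qv$ are Jacobi fields and $q$ is smooth, then
\begin{equation}\label{quot}
\dv(v^2A\nabla q)=0\ \text{ in }\Omega,\qquad v^2\partial_\nu q=0\ \text{ on }\partial\Omega .
\end{equation}

In the rest of this section we suppose that the cylinder $\{|y|<\rho\}$ carries a solution $U(r)$. Put $\vartheta=\theta(U'^2)>0$. Then
\begin{equation}\label{sep}
Q(v)=\int_\Omega\vartheta v_x^2+\int_\R Q_0\big(v(x,\cdot)\big)\,dx,
\end{equation}
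where $Q_0$ is the analogous form on the ball $B_\rho\subset\R^n$.

\begin{lemma}\label{spec}
The lowest eigenvalue of $Q_0$ with respect to $\int_{B_\rho}\vartheta v^2$ is a negative number $-\kappa^2$, $\kappa>0$, with a radial eigenfunction $V$ that is positive on $\overline{B_\rho}$. Every other eigenvalue with a radial eigenfunction is positive.
\end{lemma}

\begin{proof}
The first eigenvalue is simple, and its eigenfunction is positive and radial. It is negative because $\partial_{y_1}U$ changes sign and has eigenvalue $0$. Any other radial eigenfunction changes sign, so it is a Dirichlet eigenfunction in a ball $B_{r_0}$ with $r_0<\rho$. We have $\LL U=f'(U)U-f(U)\le0$ under $(\mathcal B_1)$, and $\LL1\le0$ under $(\mathcal B_2)$. Thus there is a supersolution which is positive on $\overline{B_{r_0}}$, and all Dirichlet eigenvalues of $B_{r_0}$ are positive.
\end{proof}

We describe even $2L$-periodic tubes by the change of variables
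\[
x=L\xi/\pi,\qquad \psi(\xi)=\varphi(x),\qquad y=\psi(\xi)z,\qquad w(\xi,z)=u(x,y).
\]
Let $\mathcal X$ be the space of pairs $(w,\psi)\in C^{2,1/2}(\R\times\overline{B_1})\times C^{2,1/2}(\R)$ which are even and $2\pi$-periodic in $\xi$, with $w$ radial in $z$ and $w=0$ for $|z|=1$. Let $\mathcal Y$ be the subspace of $C^{0,1/2}(\R\times\overline{B_1})\times C^{1,1/2}(\R)$ with the same symmetries. Let $\mathcal U\subset\R\times\mathcal X$ be the open set on which $L>0$, $\psi>0$, $w>0$ for $|z|<1$, and $z\cdot\nabla_zw<0$ for $|z|=1$. In the new variables, the expression
\[
F(L,w,\psi)=\Big(\dv\Phi(\nabla u)+f(u),\ \big(|\nabla u|^2-c^2\big)\big|_{\partial\Omega}\Big)
\]
defines a smooth map $F:\mathcal U\to\mathcal Y$. Its zeros are the even periodic tubes.

At a zero of $F$ the functions $w$ and $\psi$ are smooth. Hence the map
\[
(\dot w,\dot\psi)\mapsto v=\dot w-(\dot\psi/\psi)\,z\cdot\nabla_zw
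\]
is an isomorphism from $\mathcal X$ onto the space of $C^{2,1/2}$ functions with the above symmetries and no boundary condition. The function $v$ is the variation of $u$ at a fixed point, and the normal velocity of the boundary is $v/c$. Therefore
\begin{equation}\label{lin}
D_{(w,\psi)}F\,(\dot w,\dot\psi)=\big(\LL v,\,-2c(\partial_\nu v-\beta v)\big),
\end{equation}
which is a Fredholm operator of index zero.

Put $L_0=\pi/\kappa$, and let $Z_0\in\mathcal U$ be the cylinder regarded as a $2L_0$-periodic tube. For semilinear equations, results like the next one are in \cite{SS,FMW,RSW}.

\begin{proposition}\label{local}
Near $Z_0$, the zero set of $F$ consists of the cylinder, with $L$ varying, and of a smooth curve $s\mapsto Z_s=(L(s),w_s,\psi_s)$ with
\[
\psi_s=\rho+s\cos\xi+O(s^2)\quad\text{in }C^{2}.
\]
For small $s\ne0$, the full derivative $DF(Z_s)$ is onto, and its kernel is spanned by $\frac{d}{ds}Z_s$.
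\end{proposition}

\begin{proof}
By a Fourier expansion and Lemma \ref{spec}, the kernel of \eqref{lin} at $Z_0$ is spanned by $v=V(r)\cos\xi$. Since $V(\rho)>0$, we can normalize the corresponding vector $e_0\in\mathcal X$ by $\dot\psi=\cos\xi$. The $L$-derivative of \eqref{lin} along the cylinder maps $e_0$ to a nonzero multiple of $(\vartheta V\cos\xi,0)$. This is not in the range, by Green's formula. The theorem of Crandall and Rabinowitz \cite{CR} now gives the first assertion.

In its proof one writes $(w,\psi)$ as the cylinder plus $s(e_0+e)$, with $e$ in a complement of $e_0$. The derivative of $F/s$ with respect to $(L,e)$ is invertible at $(s,L,e)=(0,L_0,0)$, and hence nearby. This gives the second assertion.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{s3}

In this section $N=2$.

\subsection{The tangency principle}
Let $(\Omega_i,u_i)$, $i=1,2$, be bands with axis $\{y=0\}$ and profiles $\varphi_i$. Put
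\[
\mathcal O=\big\{(x,t):\ 0\le t<\min\{u_1(x,0),u_2(x,0)\}\big\}.
\]
By Proposition \ref{sym}, the relations
\[
u_i\big(x,h_i(x,t)\big)=t,\qquad 0<h_i(x,t)\le\varphi_i(x),
\]
define functions $h_i$ which are analytic in $\mathcal O$ up to $t=0$. They satisfy $\partial_th_i<0$ and $h_i(x,0)=\varphi_i(x)$. Set
\[
k=h_1-h_2 .
\]

\begin{lemma}\label{hodo}
There are a positive definite matrix $M$, a vector field $E$ and a function $\gamma$, all smooth, such that
\begin{equation}\label{keq}
\operatorname{tr}(MD^2k)+E\cdot\nabla k=0\ \text{ in }\mathcal O,\qquad c\,k_t+\gamma k_x=0\ \text{ on }\{t=0\}.
\end{equation}
\end{lemma}

\begin{proof}
Drop the index $i$. We have $\nabla u=(-h_x,1)/h_t$. Let $J$ be the Jacobian matrix of $(x,t)\mapsto(x,h)$. Differentiating $u(x,h)=t$ twice gives $J^TD^2u\,J+u_yD^2h=0$. Thus \eqref{eq}--\eqref{bc} become
\[
\operatorname{tr}\big(\mathsf M(\nabla h)D^2h\big)=f(t)h_t,\qquad c\,h_t+\sqrt{1+h_x^2}=0\ \text{ on }\{t=0\}.
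\]
Here $\mathsf M=J^{-1}AJ^{-T}$ is a smooth positive definite function of $\nabla h$ on the convex set $\{h_t<0\}$. Neither equation contains $h$ itself. Subtracting the equations for $h_1$ and $h_2$ gives \eqref{keq} with $M=\mathsf M(\nabla h_1)$.
\end{proof}

\begin{lemma}\label{reach}
Every point of $\{k>0\}$ can be joined to the line $\{t=0\}$ by a path in $\{k>0\}$.
\end{lemma}

\begin{proof}
By the monotonicity of $u_1$ and $u_2$ in $y$, the map $(x,t)\mapsto(x,h_2(x,t))$ is a homeomorphism
\[
\{k>0\}\longrightarrow\{u_1>u_2\}\cap\overline{\Omega_2}\cap\{y>0\},
\]
under which $t=0$ corresponds to $\partial\Omega_2$. Take a point of the second set. By Lemma \ref{comp}(i), a path in $\{u_1>u_2\}$ joins it to a point outside $\Omega_2$. We stop this path when it first meets $\partial\Omega_2$. The set $\{u_1>u_2\}$ is open and symmetric in $y$. So we may replace the $y$-coordinate along the path by $\max\{|y|,\varepsilon\}$, with $\varepsilon>0$ small. The preimage of the new path has the required property.
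\end{proof}

\begin{proposition}[Tangency principle]\label{tangent}
If $\varphi_1(x_0)=\varphi_2(x_0)$ and $\varphi_1'(x_0)=\varphi_2'(x_0)$ for some $x_0$, then the two bands coincide.
\end{proposition}

\begin{proof}
Let $x_0=0$. If $k\equiv0$, then $\Omega_1=\Omega_2$, and Lemma \ref{comp} applies. Suppose that $k\not\equiv0$.

By hypothesis and \eqref{keq}, $k$ and $\nabla k$ vanish at the origin. Since $k$ is analytic, its Taylor series there starts with a nonzero homogeneous polynomial $P$ of degree $d\ge2$. The terms of lowest order in \eqref{keq} give
\[
\operatorname{tr}(M(0)D^2P)=0,\qquad cP_t+\gamma(0)P_x=0\ \text{ on }\{t=0\}.
\]
After a linear change of variables $P$ is harmonic. Its zero set therefore consists of $d$ distinct lines, on which $\nabla P\ne0$ away from the origin. The line $\{t=0\}$ is not one of them, since otherwise $P_x=P_t=0$ on it. So these lines divide $\{t>0\}$ into $d+1\ge3$ sectors, on which the sign of $P$ alternates.

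Exchange the two bands if necessary. We then find three short segments $\ell_1,\ell_2,\ell_3$ issuing from the origin into $\{t>0\}$, with $\ell_2$ between the other two, such that, away from the origin,
\[
k>0\ \text{ on }\ell_2,\qquad k<0\ \text{ on }\ell_1\cup\ell_3 .
\]
By Lemma \ref{reach}, we can continue $\ell_2$ inside $\{k>0\}$ until it first meets $\{t=0\}$, at a point $(x_1,0)$. Necessarily $x_1\ne0$. We take the path polygonal and remove its loops. This yields a simple arc $\Gamma$ from the origin to $(x_1,0)$, which agrees with $\ell_2$ near the origin, lies in $\{t>0\}$ except for its endpoints, and satisfies $k\ge0$ on $\Gamma$.

Let $I$ be the open segment between the endpoints of $\Gamma$, and let $G$ be the bounded domain enclosed by the Jordan curve $\Gamma\cup I$. Then $\overline G\subset\mathcal O$, because each point outside $\mathcal O$ is joined to infinity by a vertical ray outside $\mathcal O$. Near the origin, $G$ is the sector of $\{t>0\}$ between $I$ and $\ell_2$. It therefore contains an initial part of $\ell_1$ or of $\ell_3$, and
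\[
\min_{\overline G}k<0 .
\]
The minimum is not attained on $\Gamma$. Since $k$ is not constant in $G$, the strong maximum principle shows that it is not attained in $G$. So it is attained at a point of $I$. There $k_x=0$, and $k_t>0$ by Hopf's lemma. This contradicts the boundary condition in \eqref{keq}.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Let $(\Omega,u)$ be a band with nonconstant profile $\varphi$. If $\varphi'(x_0)=0$, we apply Proposition \ref{tangent} to the band and its mirror image. It follows that the band is symmetric in $\{x=x_0\}$. The zeros of $\varphi'$ are isolated. If there are at least two, then the symmetries at two consecutive zeros show that the band is unduloidal.

Suppose instead that $\varphi'$ has at most one zero. Then $\varphi$ is monotone near $+\infty$ and tends to a limit $\rho\ge0$. We claim that $\rho>0$ and that $\{|y|<\rho\}$ carries a solution. For every $\zeta\in C_c^\infty(\R^2)$,
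\begin{equation}\label{weak}
\int_\Omega\big(\Phi(\nabla u)\cdot\nabla\zeta-f(u)\zeta\big)=-g(c)\int_{\partial\Omega}\zeta .
\end{equation}
A subsequence of the translates $u(x+j,y)$ converges locally uniformly to a Lipschitz function $u_\infty$, which vanishes for $|y|\ge\rho$. By interior estimates the convergence is locally smooth in $\{|y|<\rho\}$. Since $\int_T^\infty|\varphi'|\to0$ as $T\to\infty$, we can pass to the limit in \eqref{weak} and obtain
\[
\int_{\{|y|<\rho\}}\big(\Phi(\nabla u_\infty)\cdot\nabla\zeta-f(u_\infty)\zeta\big)=-g(c)\int_\R\big(\zeta(x,\rho)+\zeta(x,-\rho)\big)\,dx .
\]
This rules out $\rho=0$. The function $u_\infty$ is a Lipschitz solution of the Dirichlet problem in a strip, so it is smooth up to the boundary. The last identity gives $|\nabla u_\infty|=c$ there. As $u_\infty$ is nonincreasing in $|y|$, it is positive in the strip. The claim follows.

Proposition \ref{local} now provides periodic bands $Z_s$. In the $(\varphi,\varphi')$-plane they trace the closed curves
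\[
C_s:\quad\xi\mapsto(\rho+s\cos\xi,\,-\kappa s\sin\xi)+O(s^2).
\]
These curves wind once around $(\rho,0)$ and shrink to that point as $s\to0$. The curve $x\mapsto(\varphi(x),\varphi'(x))$ is nonconstant and has $(\rho,0)$ in its closure. It must therefore meet $C_s$ for small $s>0$. By Proposition \ref{tangent}, our band is a translate of $Z_s$. Then $\varphi'$ has infinitely many zeros, a contradiction.

Finally, two bands with the same neck radius are tangent at a neck after a translation, so they coincide. \qed

\begin{remark}\label{higher}
For $N\ge3$ the equation for $h$ contains a term proportional to $(N-2)/h$. It adds to \eqref{keq} a zero order term with the wrong sign for the maximum principle. This is the only obstruction to our proof of Proposition \ref{tangent} in higher dimensions.
\end{remark}

\section{Proofs of Theorems \ref{th2} and \ref{th3}}\label{s4}

Now $N\ge2$, and $(\mathcal C)$ is also assumed. Unless otherwise indicated, constants depend only on $N,f,g,c$.

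\subsection{Several a priori estimates}
For a periodic tube put $a=\max\varphi$ and $b=\min\varphi$. The function $-u_r/r$ is smooth on $\overline\Omega$. It is positive off the axis by Proposition \ref{sym}, and on the axis by Hopf's lemma for $\partial_{y_1}u$. Hence
\[
\sigma=x-\frac{r\,u_x}{u_r}
\]
is smooth on $\overline\Omega$. Both $\partial_{y_i}u$ and $\sigma\,\partial_{y_i}u=x\,\partial_{y_i}u-y_iu_x$ are Jacobi fields. Summing \eqref{quot} over $i$, and using $\varphi'=-u_x/u_r$ on $\partial\Omega$, we find
\begin{equation}\label{sigma}
\dv(u_r^2A\nabla\sigma)=0\ \text{ in }\Omega,\qquad \partial_\nu\sigma=0\ \text{ and }\ \sigma=x+\varphi\varphi'\ \text{ on }\partial\Omega .
\end{equation}

\begin{lemma}[Convexity lemma]\label{convex}
For every periodic tube other than the cylinder, the function $\varphi(x)^2+x^2$ is convex, and
\[
b<\rho<a<R,\qquad|\varphi\varphi'|\le R,\qquad|\nabla u|\le C .
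\]
\end{lemma}

\begin{proof}
We work in the meridian domain $\{0\le r\le\varphi(x)\}$. Convexity means that $\sigma$ is nondecreasing along its upper boundary. Suppose that it is not. Then there are upper boundary points $P_1$ and $P_2$, with $P_1$ to the left of $P_2$, and a number $\tau$ such that $\sigma(P_1)>\tau>\sigma(P_2)$.

The component $D$ of $\{\sigma>\tau\}$ containing $P_1$ is unbounded. Otherwise we could test \eqref{sigma} with $(\sigma-\tau)\mathbf 1_D$ and find $\sigma=\tau$ in $D$. Since $\sigma-x$ is bounded, $D$ extends to $x=+\infty$. In the same way, the component of $\{\sigma<\tau\}$ containing $P_2$ extends to $x=-\infty$. For large $T$, the topological rectangle $\{|x|\le T,\ 0\le r\le\varphi(x)\}$ thus contains disjoint paths from $P_1$ to its right side and from $P_2$ to its left side. This is impossible.

Hence $(\varphi^2)''\ge-2$. If $\varphi(0)=a$, it follows that
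\begin{equation}\label{inball}
\varphi(x)^2\ge a^2-x^2 .
\end{equation}
So $\Omega$ contains a ball of radius $a$ which touches $\partial\Omega$. If $a\ge R$, it also contains such a ball of radius $R$, contrary to Lemma \ref{comp}(ii). Similarly, if $b\ge\rho$ or $a\le\rho$, a translate of the cylinder would touch $\Omega$ from inside or from outside. Next, we have $R^2\ge\varphi(x+s)^2\ge2s\,\varphi(x)\varphi'(x)-s^2$ for all $s$. The choice $s=\varphi(x)\varphi'(x)$ gives $|\varphi\varphi'|\le R$.

Under $(\mathcal B_2)$, the maximum principle for $\LL$, applied to the directional derivatives of $u$, gives $|\nabla u|\le c$. Under $(\mathcal B_1)$ there are two cases. If $f\ge0$, then $f(t)\le C(1+t)$. If $f(t_*)<0$ for some $t_*>0$, then $f<0$ on $[t_*,\infty)$, and so $\max u<t_*$. In both cases Lemma \ref{grad} applies.
\end{proof}

\begin{lemma}\label{reg}
Let $\delta>0$ and $m\ge1$. If a periodic tube satisfies $\varphi(x_0)\ge\delta$, then the derivatives of order at most $m$ of $\varphi$ at $x_0$, and of $u$ on $\overline\Omega\cap\{x=x_0\}$, are bounded by a constant $C(\delta,m)$.
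\end{lemma}

\begin{proof}
By Lemma \ref{convex}, $\LL$ is uniformly elliptic with bounded coefficients, and $\varphi^2$ is $2R$-Lipschitz. In view of interior estimates and rotational symmetry, it suffices to work in a ball about $P=(x_0,\varphi(x_0)e_1)$. Its radius depends only on $\delta$, and it is reduced at each step below.

In this ball $\Omega$ is a subgraph in the direction $y_1$, with controlled Lipschitz constant. The Jacobi field $v=-\partial_{y_1}u$ is positive, and $v=c\,\nu\cdot e_1\ge c_0(\delta)>0$ on $\partial\Omega$. The weak Harnack inequality at the boundary \cite[Theorem 8.26]{GT} gives $v\ge c_1(\delta)>0$ in $\Omega$ near $P$.

Thus $q=u_x/v$ is a bounded solution of the uniformly elliptic conormal problem \eqref{quot} in a Lipschitz domain. After flattening and reflection, the De Giorgi--Nash theorem bounds $q$ in $C^{0,\alpha}$. Since $q(x,\varphi(x)e_1)=\varphi'(x)$, we get a $C^{1,\alpha}$ bound for $\varphi$. The components of $\nabla u$ are annihilated by $\LL$, and $\nabla u=-c\nu$ on $\partial\Omega$. By \cite[Theorem 8.29]{GT}, $u$ is bounded in $C^{1,\alpha}$, possibly with a smaller $\alpha$.

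Suppose now that $u$ and $\varphi$ are bounded in $C^{j,\alpha}$ for some $j\ge1$. The Schauder estimates for \eqref{quot} bound $q$ in $C^{j,\alpha}$, and hence $\varphi$ in $C^{j+1,\alpha}$. Those for the Dirichlet problem then bound $\nabla u$ in $C^{j,\alpha}$. The lemma follows by induction.
\end{proof}

Let $\NN$ be the set of zeros of $F$ which are not cylinders and which satisfy $u_x\le0$ in the \emph{cell} $\Omega\cap\{0<x<L\}$. The strong maximum principle, Hopf's lemma and the condition $\partial_\nu u_x=\beta u_x$ show that $u_x<0$ on $\overline\Omega\cap\{0<x<L\}$. So the elements of $\NN$ are unduloidal, with $a=\varphi(0)$ and $b=\varphi(L)=\psi(\pi)$.

For any zero of $F$, let $\mu_1<\mu_2$ be the first two eigenvalues of $Q$ on the $H^1$ functions of the cell which vanish for $x=0$ and $x=L$. By the min-max principle they are continuous on $F^{-1}(0)$. Unless the tube is a cylinder, $u_x$ is an eigenfunction with eigenvalue $0$. Hence $\mu_1=0$ on $\NN$. For the cylinder, \eqref{sep} and Lemma \ref{spec} show that $\mu_1$ has the sign of $L_0-L$.

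\begin{lemma}\label{open}
The set $\NN$ is open in $F^{-1}(0)$, and $Z_s\in\NN$ for small $s>0$.
\end{lemma}

\begin{proof}
We have $\mu_2>0$ near any point of $\NN$ and near $Z_0$. For a nearby zero of $F$ which is not a cylinder, $u_x$ is therefore a first eigenfunction and has one sign in the cell. This sign is negative when $\psi(0)>\psi(\pi)$.
\end{proof}

\begin{lemma}\label{period}
There are $\delta_0,C>0$ such that every element of $\NN$ satisfies:
\begin{itemize}
\item[(i)] $L-x\le C\varphi(x)$ whenever $0\le x\le L$ and $\varphi(x)\le\delta_0$;
\item[(ii)] $L\le C$;
\item[(iii)] $L\ge1/C(\delta)$ if $b\ge\delta>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Integrate \eqref{eq} over the part of $\Omega$ between the sections at $x$ and at $L$. Since $u$ and $\nabla u$ are bounded and $\varphi$ is decreasing, the quantity $\Lambda(x)=\int_x^L\varphi^{n-1}$ satisfies
\[
g(c)\Lambda(x)\le C\varphi(x)\Lambda(x)+C\varphi(x)^n .
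\]
If $\delta_0$ is small and $\varphi(x)\le\delta_0$, this gives $\Lambda\le C\varphi^n$ on $[x,L]$. Therefore
\[
-(\Lambda^{1/n})'=\tfrac1n\,\varphi^{n-1}\Lambda^{(1-n)/n}\ge1/C\quad\text{on }[x,L).
\]
Integration yields $L-x\le C\Lambda(x)^{1/n}\le C\varphi(x)$.

(ii) Suppose that $L_j\to\infty$. By (i), $\delta_0<\varphi_j<R$ on $[0,L_j/2]$ for large $j$. Since $\varphi_j$ is monotone, this interval has subintervals whose lengths tend to infinity and on which the oscillation of $\varphi_j$ tends to zero. We translate their midpoints to the origin. By Lemma \ref{reg}, a subsequence converges locally smoothly to a solution in a straight cylinder; the limit is positive by monotonicity in $r$. Since $\mu_1=0$ for each $j$, the limit satisfies $Q(v)\ge0$ for all smooth $v$ with bounded support. By \eqref{sep}, this fails for $v=V(r)\zeta(x)$ when $\int\zeta'^2<\kappa^2\int\zeta^2$.

(iii) By Lemma \ref{reg}, $|\beta|\le C(\delta)$ and $y\cdot\nu\ge1/C(\delta)$ on $\partial\Omega$. Let $v=u_x$, and take all integrals over $0<x<L$. The divergence theorem for the field $(0,v^2y)$ gives $\int_{\partial\Omega}v^2\le C(\delta)\int_\Omega(v^2+|v||\nabla v|)$. From $Q(v)=0$ and Poincar\'e's inequality in $x$, we conclude that
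\[
\int_\Omega|\nabla v|^2\le C(\delta)\int_\Omega v^2\le C(\delta)L^2\int_\Omega|\nabla v|^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{compact}
Consider a sequence in $\NN$ whose neck radii $b_j$ converge to $b\in[0,\rho]$.
\begin{itemize}
\item[(i)] If $0<b<\rho$, a subsequence converges in $\R\times\mathcal X$ to an element of $\NN$.
\item[(ii)] If $b=\rho$, the sequence converges smoothly to $Z_0$.
\item[(iii)] If $b=0$, then $L_j\to R$ and $\varphi_j(x)\to\sqrt{R^2-x^2}$ uniformly on $[-R,R]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b>0$. By Lemmas \ref{convex}, \ref{reg} and \ref{period}, every subsequence has a smoothly convergent subsequence. The limit satisfies $u_r\le0$, with strict inequality on the boundary by \eqref{bc}. So it lies in $\mathcal U$. It is a zero of $F$ with neck radius $b$, with $u_x\le0$ in the cell, and with $\mu_1=0$. If $b<\rho$, it is not the cylinder, and (i) follows. If $b=\rho$, it is the cylinder by Lemma \ref{convex}, and $\mu_1=0$ forces $L=L_0$. This proves (ii).

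Let $b=0$. By \eqref{inball}, $L_j^2\ge\rho^2-b_j^2$. After passing to a subsequence, $L_j\to L_\infty\in[\rho,\infty)$, and $\varphi_j\to\varphi_\infty$ and $u_j\to u_\infty$ locally uniformly. We have $\varphi_\infty(L_\infty)=0$, while $\varphi_\infty>0$ on $(-L_\infty,L_\infty)$ by Lemma \ref{period}(i). Over this interval the convergence is locally smooth up to the boundary, by Lemma \ref{reg}.

The function $\sigma_j$ equals $0$ for $x=0$ and $L_j$ for $x=L_j$. By \eqref{sigma}, among the functions on the cell with these values, it minimizes
\[
\mathcal E_j(\sigma)=\int(\partial_ru_j)^2A_j\nabla\sigma\cdot\nabla\sigma .
\]
Points have zero capacity in $\R^N$. So there are functions $\chi_j$, equal to $1$ on the ball of radius $b_j$ about $(L_j,0)$ and supported in the concentric ball of radius $\rho/2$, such that $\int|\nabla\chi_j|^2\to0$. Hence $\mathcal E_j(\sigma_j)\le\mathcal E_j(L_j\chi_j)\to0$.

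It follows that the function $\sigma$ of the limit is constant, and so it is zero. This means that $x\,\partial_ru_\infty=r\,\partial_xu_\infty$ and $x+\varphi_\infty\varphi_\infty'=0$ for $|x|<L_\infty$. Thus $\varphi_\infty^2=L_\infty^2-x^2$ there, and $u_\infty$ is a radial solution in the ball of radius $L_\infty$. By Lemma \ref{comp}, $L_\infty=R$. Since the limit does not depend on the subsequence, (iii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
By Lemma \ref{compact}, it suffices to show that every $b_1\in(0,\rho)$ is the neck radius of an element of $\NN$.

We use the degree modulo two \cite{Sm,FPR}. Let $\mathcal G$ be a smooth Fredholm map of index zero between Banach spaces, proper on the closure of an open set $\mathcal W$. Then the number of preimages in $\mathcal W$ has the same parity for all regular values in one component of the complement of $\mathcal G(\partial\mathcal W)$. We apply this to
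\[
\mathcal G:\mathcal U\to\mathcal Y\times\R,\qquad \mathcal G(L,w,\psi)=\big(F(L,w,\psi),\psi(\pi)\big).
\]
By \eqref{lin}, this map is Fredholm of index zero near $F^{-1}(0)$.

Choose $b_2\in(b_1,\rho)$ close to $\rho$. By Lemma \ref{compact}(ii) and Proposition \ref{local}, every element of $\NN$ with neck radius $b_2$ is of the form $Z_s$ with $s$ small. Now $\frac d{ds}\psi_s(\pi)=-1+O(s)$. Together with Lemma \ref{open}, this shows that there is exactly one such element. By Proposition \ref{local}, it also shows that $D\mathcal G$ is invertible there.

The set $\mathcal K$ of elements of $\NN$ with neck radius in $[b_1,b_2]$ is compact, by Lemma \ref{compact}(i). Fredholm maps are locally proper, and $\NN$ is open in $F^{-1}(0)$. So $\mathcal K$ has an open neighborhood $\mathcal W$, with $\overline{\mathcal W}\subset\mathcal U$, such that $\mathcal G$ is proper and Fredholm of index zero on $\overline{\mathcal W}$ and $F^{-1}(0)\cap\overline{\mathcal W}\subset\NN$. The segment $\{0\}\times[b_1,b_2]$ then avoids $\mathcal G(\partial\mathcal W)$. Its endpoint $(0,b_2)$ is a regular value with exactly one preimage in $\mathcal W$. Therefore $(0,b_1)$ has a preimage in $\mathcal W$, and this is the required element of $\NN$. \qed

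\subsection{Proof of Theorem \ref{th3}}
A bounded solution domain is a disk by \cite{Se}, and its radius is $R$ by Lemma \ref{comp}. An unbounded one which lies in a strip is a band after a rotation. By Theorem \ref{th1}, it is the strip $\{|y|<\rho\}$ or it is unduloidal. In the second case its neck radius $b$ lies in $(0,\rho)$, by Lemma \ref{convex}. It is then a translate of $\Omega_b$, again by Theorem \ref{th1}.

Uniqueness and Lemma \ref{compact}(i) show that $\Omega_b$ depends continuously on $b$, as an element of $\R\times\mathcal X$. Its bulge radius is thus a continuous function of $b$, and it is injective by Proposition \ref{tangent}. It tends to $R$ as $b\to0$ and to $\rho$ as $b\to\rho$. Hence it is a decreasing bijection from $(0,\rho)$ onto $(\rho,R)$. \qed

\begin{thebibliography}{99}

\bibitem{BO} {\sc H.~Brezis and L.~Oswald}, {\em Remarks on sublinear elliptic equations}, Nonlinear Anal., 10 (1986), pp.~55--64.

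\bibitem{CWZ} {\sc D.~Cao, J.~Wei, and W.~Zhan}, {\em Symmetry in Serrin-type overdetermined problems}, arXiv preprint, June 2025.

\bibitem{CFM} {\sc A.~Cerezo, I.~Fern\'andez, and P.~Mira}, {\em On the classification of Serrin planar domains}, arXiv:2601.09649.

\bibitem{CR} {\sc M.~G. Crandall and P.~H. Rabinowitz}, {\em Bifurcation from simple eigenvalues}, J. Functional Analysis, 8 (1971), pp.~321--340.

\bibitem{DDMW} {\sc J.~D\'avila, M.~del Pino, M.~Musso, and M.~H. Wheeler}, {\em Overhanging solitary water waves}, arXiv preprint, 2024.

\bibitem{DPW} {\sc M.~del Pino, F.~Pacard, and J.~Wei}, {\em Serrin's overdetermined problem and constant mean curvature surfaces}, Duke Math. J., 164 (2015), pp.~2643--2722.

\bibitem{FMW} {\sc M.~M. Fall, I.~A. Minlend, and T.~Weth}, {\em Unbounded periodic solutions to Serrin's overdetermined boundary value problem}, Arch. Ration. Mech. Anal., 223 (2017), pp.~737--759.

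\bibitem{FM} {\sc B.~Fiedler and J.~Mallet-Paret}, {\em A Poincar\'e--Bendixson theorem for scalar reaction diffusion equations}, Arch. Rational Mech. Anal., 107 (1989), pp.~325--345.

\bibitem{FPR} {\sc P.~M. Fitzpatrick, J.~Pejsachowicz, and P.~J. Rabier}, {\em The degree of proper $C^2$ Fredholm mappings. I}, J. Reine Angew. Math., 427 (1992), pp.~1--33.

\bibitem{FL} {\sc R.~L. Frank and E.~Lenzmann}, {\em Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math., 210 (2013), pp.~261--318.

\bibitem{Gi} {\sc D.~Gilbarg}, {\em Uniqueness of axially symmetric flows with free boundaries}, J. Rational Mech. Anal., 1 (1952), pp.~309--320.

\bibitem{GT} {\sc D.~Gilbarg and N.~S. Trudinger}, {\em Elliptic partial differential equations of second order}, Springer-Verlag, Berlin, 2001.

\bibitem{HM} {\sc L.~Hauswirth and P.~Mira}, {\em All Serrin bands are unduloidal}, arXiv:2610.20581.

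\bibitem{KN} {\sc D.~Kinderlehrer and L.~Nirenberg}, {\em Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), 4 (1977), pp.~373--391.

\bibitem{KKS} {\sc N.~J. Korevaar, R.~Kusner, and B.~Solomon}, {\em The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom., 30 (1989), pp.~465--503.

\bibitem{Mi} {\sc P.~Mira}, {\em Overdetermined elliptic problems in topological disks}, J. Differential Equations, 264 (2018), pp.~6994--7005.

\bibitem{RS} {\sc A.~Ros and P.~Sicbaldi}, {\em Geometry and topology of some overdetermined elliptic problems}, J. Differential Equations, 255 (2013), pp.~951--977.

\bibitem{RSW} {\sc D.~Ruiz, P.~Sicbaldi, and J.~Wu}, {\em Overdetermined elliptic problems in onduloid-type domains with general nonlinearities}, J. Funct. Anal., 283 (2022), Paper No. 109705.

\bibitem{SS} {\sc F.~Schlenk and P.~Sicbaldi}, {\em Bifurcating extremal domains for the first eigenvalue of the Laplacian}, Adv. Math., 229 (2012), pp.~602--632.

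\bibitem{Se} {\sc J.~Serrin}, {\em A symmetry problem in potential theory}, Arch. Rational Mech. Anal., 43 (1971), pp.~304--318.

\bibitem{Si} {\sc P.~Sicbaldi}, {\em New extremal domains for the first eigenvalue of the Laplacian in flat tori}, Calc. Var. Partial Differential Equations, 37 (2010), pp.~329--344.

\bibitem{Sm} {\sc S.~Smale}, {\em An infinite dimensional version of Sard's theorem}, Amer. J. Math., 87 (1965), pp.~861--866.

\end{thebibliography}

\end{document}
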